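\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{define}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem*{cond*}{Condition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\frakP}{\mathfrak{P}}
\newcommand{\vecb}{\mathbf{b}}
\newcommand{\SPn}{\textup{(SP$_n$)}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dens}{dens}

\title{The support problem for generic linear recurrences}
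\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u$ and $v$ be linear recurrences over a number field such that, for every $n$,
each prime dividing $u_n$ also divides $v_n$.
If the characteristic polynomial of $u$ has degree $d\geq 400$ and Galois group $S_d$,
we prove that $v$ is the product of $u$ and a linear recurrence.
So for such $u$ the Hadamard quotient theorem needs no information on multiplicities.
If the hypothesis holds only for a set of indices of positive upper density,
we get the same conclusion along an arithmetic progression.
It follows that two recurrences of this type whose terms have the same prime divisors
differ by a geometric factor.
\end{abstract}

\section{Introduction}

Let $u$ and $v$ be linear recurrences with values in a number field $K$.
Fix a set $S$ of primes of $K$ of Dirichlet density $0$.
For an integer $n\geq 0$, consider the following condition:

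\begin{cond*}[SP$_n$]
Every prime of $K$ outside $S$ which divides $u_n$ also divides $v_n$.
\end{cond*}

We say that $u$ \emph{divides} $v$ if there is a linear recurrence $w$ with $v_n=u_nw_n$ for all $n$.
The support problem for linear recurrences is the following:

\begin{question}\label{question}
If \SPn{} holds for all $n\geq 0$, does $u$ divide a power of $v$?
\end{question}

For $u_n=x^n-1$ and $v_n=y^n-1$ this is the problem of Erd\H{o}s which was solved by
Corrales-Rodrig\'a\~nez and Schoof (\cite{CS}).
Here the condition compares the orders of the reductions of two points.
In this form it was studied on abelian varieties and tori
by Khare and Prasad (\cite{KP}), Larsen (\cite{Larsen}) and Perucca (\cite{Perucca}).
Demeyer and Perucca deduced that these orders determine an abelian variety
together with a point generating a dense subgroup (\cite[Theorem 1.2]{DP}).

A general recurrence describes the primes at which the powers of a point meet a divisor
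rather than a subgroup. Kummer theory, on which the above results are based, does not produce such primes.
Corvaja and Noguchi raised the support problem for divisors in \cite{CN}.
For tori they solved the version in which primes are counted with multiplicity.
For supports they obtained a weaker statement, using work of Barsky, B\'ezivin and Schinzel (\cite{BBS}).

The version with multiplicities is well understood.
If $v_n/u_n$ is always integral then $u$ divides $v$,
by the Hadamard quotient theorem of Pourchet and van der Poorten (\cite{vdP}).
Corvaja and Zannier treated the case where the quotient is integral infinitely often (\cite{CZ}),
and Levin bounded the greatest common divisor of $u_n$ and $v_n$ (\cite{Levin}).
These results do not answer Question~\ref{question},
because the known lower bounds for the radical of $u_n$ are far too weak.

In this paper we answer Question~\ref{question} when $u$ is generic of large order and $v$ is arbitrary.

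\begin{define}
A recurrence $u$ over $K$ is \emph{generic of order $d$} if
$$u_n=a_1\alpha_1^n+\dots+a_d\alpha_d^n\qquad(a_i,\alpha_i\in\bar K^*),$$
where $\Gal(\bar K/K)$ acts on the $\alpha_i$ as the full symmetric group $S_d$
and no quotient $\alpha_i/\alpha_j$ with $i\neq j$ is a root of unity.
\end{define}

For $d\geq5$ the last requirement follows from the first, since $S_d$ is not solvable.
Almost all polynomials of a given degree have symmetric Galois group.
For an explicit example, take any non-zero sequence of integers with $u_{n+d}=u_{n+1}+u_n$ and $d\geq 5$ (\cite{Osada}).

\begin{theorem}\label{main}
Let $u$ be a generic recurrence of order $d\geq400$ over $K$ and let $v$ be any linear recurrence over $K$.
Let $M$ be the number of roots of unity in the group generated by the roots of $u$ and $v$.
For every $r\in\{0,\dots,M-1\}$, one of the following holds:
\begin{enumerate}
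\item the recurrence $(u_{Mn+r})_n$ divides the recurrence $(v_{Mn+r})_n$;
\item the integers $n\equiv r \pmod M$ which satisfy \SPn{} have density $0$.
\end{enumerate}
In particular, if \SPn{} holds for all $n\geq0$ then $u$ divides $v$.
\end{theorem}

The progressions are needed, as is shown by $v_n=u_n+1+(-1)^n$.
From Theorem~\ref{main} we get a counterpart of \cite[Theorem 1.2]{DP}:

\begin{theorem}\label{unicity}
Let $u$ and $v$ be generic recurrences over $K$, both of order at least $400$.
Suppose that $u_n$ and $v_n$ have the same prime divisors outside $S$
for a set of $n$ of positive upper density.
Then there exist $c,\lambda\in K^*$ such that $v_n=c\lambda^nu_n$ for all $n$.
\end{theorem}

Both theorems are unconditional.
Under the generalized Riemann hypothesis (GRH) we also answer Question~\ref{question}
for generic $u$ of every order $d\geq 3$, see Theorem~\ref{grh}.
We do not settle the question in general.
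Our method needs Galois action on the roots, so it says nothing about $u_n=3^n+2^n+1$.

We work with primes whose Frobenius permutes the roots of $u$ as a long cycle times a transposition.
An interpolation determinant shows that the roots in the long cycle have large order.
By a sum-product estimate, $u_n$ then vanishes modulo a prime of norm $p$ for a proportion about $1/p$ of all $n$.
The main step is to show that these zeros cannot all be zeros of $v$.
The transposition lets us eliminate one variable,
which reduces this to a weak bound for the zeros of a single polynomial.
Kummer theory is used only for the roots of $v$ which are unrelated to those of $u$.

Roskam (\cite{Roskam}) and J\"arviniemi (\cite{Jarviniemi}) already used primes of a special splitting type
to find prime divisors of generic recurrences, under a generalized Artin conjecture and under GRH respectively.
From \cite{Jarviniemi} we take the idea of moving $n$ in progressions
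along which the roots in a Frobenius orbit act through their norm.

\section{Two results on finite fields}

We write $\dens(Z)$ for the density of a periodic set $Z\subseteq\Z$
and $|\vecb|$ for the maximum norm of a vector $\vecb\in\Z^s$.
The first result is an elementary substitute for the Larsen--Pink inequality (\cite{LP}).
Its proof uses the classical device of covering a group by random translates of a set.

\begin{lemma}\label{covering}
Let $k$ be a finite field and let $e\geq1$ and $T\geq4e$.
Let $\theta\in(k^*)^s$ be such that $\theta_1^{b_1}\cdots\theta_s^{b_s}\neq1$ whenever $0<|\vecb|\leq T$.
Let $P$ be a non-zero Laurent polynomial over $k$ with exponents in $[-e,e]^s$. Then
$$\dens\{j\mid P(\theta_1^j,\dots,\theta_s^j)=0\}\leq\frac{4e\log|k|}{T}.$$
\end{lemma}

\begin{proof}
Call this density $\rho$ and suppose that $\rho>0$. View the zeros as a subset of $\Z/(|k|-1)\Z$.
Choose $h=\lceil\rho^{-1}\log|k|\rceil$ translates of this subset independently at random.
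The expected number of points which they miss is $(|k|-1)(1-\rho)^h<1$.
So there are $j_1,\dots,j_h$ such that the non-zero Laurent polynomial
$$\prod_{i=1}^hP(\theta_1^{j_i}X_1,\dots,\theta_s^{j_i}X_s)$$
vanishes at every power of $\theta$.
Distinct characters are linearly independent,
so two of its monomials take the same value at $\theta$.
Hence $2he>T$, which gives $\rho^{-1}\log|k|>T/2e-1\geq T/4e$.
\end{proof}

From now on $m$ is the prime number $397$ and $\Phi(X)=1+X+\dots+X^{m-1}$.

\begin{lemma}\label{trace}
Let $p$ be a large prime and let $q=p^m$.
Let $g\in\F_q^*$ have order $N$, where $N$ divides $\Phi(p)$ and $N\geq p^{m/2-9/5}$.
Then, uniformly for $c\in\F_q^*$ and $a\in\F_p$,
$$\dens\{j\mid\Tr_{\F_q/\F_p}(cg^j)=a\}=\frac{1+O(p^{-1/25})}{p}.$$
\end{lemma}

\begin{proof}
We use the following estimate of Mohammadi (\cite[Theorem 3]{Mohammadi}).
If $\gcd(N,p^\nu-1)\ll p^{\nu/2}$ for all proper divisors $\nu$ of $m$,
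then every non-trivial additive character $\psi$ of $\F_q$ satisfies
$$\Bigl|\sum_{j=1}^N\psi(g^j)\Bigr|\ll q^{1/8}N^{49/66}+q^{31/264}N^{25/33}.$$
It applies because $m$ is prime and $\gcd(\Phi(p),p-1)$ divides $m$.
By the lower bound for $N$, the mean value of $\psi(g^j)$ is
$$\ll p^{(122.4-m)/264}+p^{(115.2-m)/264}\ll p^{-26/25}.$$
The statement follows from the orthogonality of the additive characters of $\F_p$.
\end{proof}

The bound $400=m+3$ comes from this lemma.
The earlier estimate of Bourgain and Chang (\cite{BC}) would give our results with an unspecified absolute constant.

\section{Preliminaries on linear recurrences}

A linear recurrence over $K$ is a map $v\colon\Z\to K$ of the form $v_n=\sum_jb_j(n)\beta_j^n$,
where the \emph{roots} $\beta_j\in\bar K^*$ are distinct and the $b_j$ are non-zero polynomials.
This expression is unique, so $\Gal(\bar K/K)$ permutes the pairs $(b_j,\beta_j)$.

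Let $\Lambda\subseteq\bar K^*$ be a finitely generated torsion-free group.
We write $\calR(\Lambda)$ for the group ring of $\Lambda$ over $\bar K[t]$,
and we identify $t^k[\lambda]$ with the sequence $n\mapsto n^k\lambda^n$.
This ring is a unique factorization domain of dimension $1+\operatorname{rank}\Lambda$,
and its units are the elements $c[\lambda]$ with $c\in\bar K^*$.
Suppose that $\Lambda$ is Galois stable and that $v=uw$ in $\calR(\Lambda)$,
where $u\neq0$ and $v$ have values in $K$.
Then $w$ is Galois invariant, so it has values in $K$.

Restricting sequences to a progression $Q\Z+r$ gives an isomorphism
\begin{equation}\label{restriction}
\calR(\Lambda)\to\calR(\Lambda^Q);\qquad t\mapsto Qt+r;\qquad[\lambda]\mapsto\lambda^r[\lambda^Q].
\end{equation}
The restriction of a generic recurrence is again generic of the same order.

Let $u$ be generic of order $d\geq3$. We put $x_i=\alpha_i/\alpha_d$ and
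$$F=[\alpha_d]^{-1}u=a_d+a_1[x_1]+\dots+a_{d-1}[x_{d-1}].$$

\begin{lemma}\label{prime}
The numbers $x_1,\dots,x_{d-1}$ are multiplicatively independent.
If they belong to $\Lambda$, then $F$ is a prime element of $\calR(\Lambda)$.
\end{lemma}

\begin{proof}
A non-trivial relation has the form $\prod\alpha_k^{e_k}=1$ with $e_i\neq e_j$ for some $i,j$.
Dividing it by its image under the transposition $(i\,j)$ shows that $\alpha_i/\alpha_j$ is a root of unity,
which is excluded.

Embed $\Lambda$ in a lattice with a basis $y_1,y_2,\dots$ such that $x_i=y_i^N$ for $i<d$ and some $N\geq1$.
In the corresponding ring of Laurent polynomials we have $F=a_d+\sum a_iY_i^N$.
This is irreducible, because it defines a smooth projective hypersurface of positive dimension.
An element of $\calR(\Lambda)$ which becomes a unit in the larger ring is a monomial and was already a unit.
So $F$ is irreducible in $\calR(\Lambda)$.
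\end{proof}

We will have to show that \SPn{} often fails in the following situation:

\begin{cond*}[ND]
The recurrence $u$ is generic of order $d\geq3$,
the group $\Lambda$ generated by the roots of $u$ and $v$ is torsion-free,
and $v\notin u\calR(\Lambda)$.
\end{cond*}

By \eqref{restriction}, this condition and the number of roots of $v$
are preserved when we restrict to a progression.

Assume (ND). Let $\Lambda_0$ consist of the elements of $\Lambda$
which have a positive power in $\langle x_1,\dots,x_{d-1}\rangle$.
Both $\Lambda$ and $\Lambda_0$ are Galois stable and $\Lambda/\Lambda_0$ is torsion-free.
By grouping the roots of $v$ we can write
\begin{equation}\label{decomposition}
v=[\lambda_1]G_1+\dots+[\lambda_J]G_J,
\end{equation}
where the $\lambda_i\in\Lambda$ are distinct modulo $\Lambda_0$ and $G_i\in\calR(\Lambda_0)$.
Here $J$ is at most the number of roots of $v$.
By (ND) we may suppose that $F$ does not divide $G_1$.

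\begin{lemma}\label{elimination}
Let $\Lambda'$ be a subgroup of $\Lambda_0$ of rank $d-2$.
Then the ideal $(F,G_1)$ of $\calR(\Lambda_0)$ contains a non-zero element of $\calR(\Lambda')$.
\end{lemma}

\begin{proof}
The ring $\calR(\Lambda_0)$ has dimension $d$.
By Lemma~\ref{prime}, its quotient by $(F,G_1)$ is a finitely generated $\bar K$-algebra of dimension at most $d-2$.
So any $d-1$ elements of the quotient are algebraically dependent.
Apply this to $t$ and a basis of $\Lambda'$, which are algebraically independent in $\calR(\Lambda_0)$.
\end{proof}

\section{Reductions with prescribed Frobenius}

Let $E/K$ be a finite Galois extension and let $\sigma\in\Gal(E/K)$.

\begin{define}
A prime $\frakP$ of $E$ over the rational prime $p$ is a \emph{$\sigma$-prime}
if $\sigma(y)\equiv y^p\pmod\frakP$ for all algebraic integers $y\in E$.
\end{define}

The congruence then holds for all $\frakP$-integral $y$, and the prime of $K$ below $\frakP$ has norm $p$.
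Whenever finitely many non-zero algebraic numbers have been fixed,
we tacitly leave out the primes at which one of them is not a unit.
For sets of rational primes, upper and lower density mean natural densities relative to all primes.

The following is a version with prescribed Frobenius of the Kummer theoretic arguments in \cite{Schinzel} and \cite{CS}.

\begin{prop}\label{kummer}
Let $\Lambda_0\subseteq\Lambda\subseteq E^*$ be finitely generated Galois stable groups
such that $\Lambda$ and $\Lambda/\Lambda_0$ are torsion-free.
Let $\nu_1,\dots,\nu_k\in\Lambda\setminus\Lambda_0$.
For a set of rational primes $p$ of positive lower density,
there is a $\sigma$-prime $\frakP$ over $p$ such that no $(\nu_i\bmod\frakP)$ belongs to $(\Lambda_0\bmod\frakP)$.
\end{prop}

\begin{proof}
Given $\nu\in\Lambda\setminus\Lambda_0$, we construct a finite Galois extension $E_2$ of $K$ containing $E$
and an extension $\tau$ of $\sigma$ to $E_2$
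such that $\nu$ does not belong to $\Lambda_0$ modulo any $\tau$-prime.
The proposition follows by doing this successively for $\nu_1,\dots,\nu_k$,
each time replacing $(E,\sigma)$ by $(E_2,\tau)$,
and then applying the Chebotarev Density Theorem to the primes of $K$ of degree one.

Let $f$ be the order of $\sigma$.
Choose a prime $\ell\equiv1\pmod f$ so large that $\ell$ is unramified in $E$,
that $\nu\notin\Lambda_0\Lambda^\ell$ and that $\Lambda\cap E^{*\ell}=\Lambda^\ell$.
The last property holds for large $\ell$ because $\Lambda$ has finite index in its saturation in $E^*$.
Put $E_1=E(\mu_\ell)$ and $E_2=E_1(\Lambda^{1/\ell})$.
Since $[E_1:E]$ is coprime to $\ell$, Kummer theory identifies $\Gal(E_2/E_1)$ with $\Hom(\Lambda,\mu_\ell)$.

The action of $\sigma$ on the $\F_\ell$-vector space $\Lambda/\Lambda_0\Lambda^\ell$ is diagonalizable.
So there are $\phi\in\Hom(\Lambda,\mu_\ell)$ and $c\in\F_\ell^*$ with
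$$\phi(\Lambda_0)=1,\qquad\phi(\nu)\neq1,\qquad\phi\circ\sigma=\phi^c,\qquad c^f=1.$$
As $\ell$ is unramified in $E$, some $\tau_0\in\Gal(E_2/K)$ extends $\sigma$ and acts on $\mu_\ell$ as the $c$-th power.
Conjugation by $\tau_0$ sends $\chi\in\Hom(\Lambda,\mu_\ell)$ to $(\chi\circ\sigma^{-1})^c$,
so $\phi$ commutes with $\tau_0$.
Also $\tau_0^f$ lies in $\Gal(E_2/E_1)$.
Let $\rho$ be the unique element of this group with $\rho^f=\phi\tau_0^{-f}$.
Then $\rho$ commutes with $\tau_0$, and $\tau=\rho\tau_0$ satisfies $\tau^f=\phi$.

Modulo a $\tau$-prime over $p$ we get, for all $y\in\Lambda$,
$$y^{(p^f-1)/\ell}\equiv\tau^f(y^{1/\ell})/y^{1/\ell}=\phi(y).$$
So the exponent $(p^f-1)/\ell$ kills the reduction of $\Lambda_0$ but not that of $\nu$.
\end{proof}

The next result is proved in the Appendix.

\begin{prop}\label{large-order}
Let $\xi\in E^*$ be such that $\xi\,\sigma(\xi)\cdots\sigma^{m-1}(\xi)=1$,
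and suppose that $\xi$ is not a root of unity.
For $L\geq1$, the number of $\sigma$-primes $\frakP$ with $\ord(\xi\bmod\frakP)\leq L$ is $O(L^{2/(m-1)})$.
\end{prop}

For a transposition we have to get slightly past the square root.
This is done by the argument of Erd\H{o}s and Murty (\cite{EM}).

\begin{lemma}\label{erdos-murty}
Let $\omega\in E^*$ be such that $\sigma(\omega)=\omega^{-1}$, and suppose that $\omega$ is not a root of unity.
The primes $p$ which lie below a $\sigma$-prime $\frakP$ with
$\ord(\omega\bmod\frakP)<\sqrt p\,(\log p)^3$ have density $0$.
\end{lemma}

\begin{proof}
We count such $p\leq X$. Let $y=\sqrt X/\log X$ and $z=\sqrt X(\log X)^3$.
The non-zero number $\prod_{n\leq y}(\omega^n-1)$ has logarithmic height $O(y^2)$,
so the order is at most $y$ for only $O(y^2)=o(X/\log X)$ primes.
In the other cases the order is a divisor of $p+1$ in $(y,z]$.
Write $z=y^{1+\varepsilon}$.
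Since $y\leq\sqrt X$ and $2y\leq z\leq y^2$, Ford's results \cite[Theorems 1(v) and 6]{Ford} say that
$p+1$ has such a divisor for $O(\varepsilon^{0.08}X/\log X)$ primes $p\leq X$.
Finally, $\varepsilon\to0$ as $X\to\infty$.
\end{proof}

The polynomial $\Phi$ is separable modulo every prime other than $m$,
and its values are never divisible by $m^2$.
So it has at most $m$ roots modulo any prime power.

\begin{lemma}\label{smooth}
Let $0<\eta\leq1/4$ and let $\Phi(p)_\eta$ be the largest divisor of $\Phi(p)$ composed of primes up to $p^\eta$.
The primes $p$ with $\Phi(p)_\eta>p^{1/4}$ have upper density $O(\eta)$, with an absolute implied constant.
\end{lemma}

\begin{proof}
Consider the primes $p\in(\sqrt X,X]$.
Discard the $O(X^{1/2+\eta})$ of them for which $\Phi(p)$ is divisible by
a prime power $\ell^k>\sqrt X$ with $\ell\leq X^\eta$.
For the others and for large $X$, the Brun--Titchmarsh inequality gives
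$$\sum_p\log\Phi(p)_\eta\ll\frac{X}{\log X}\sum_{\ell\leq X^\eta}\sum_{k\geq1}\frac{\log\ell}{\ell^k}\ll\eta X.$$
A prime with $\Phi(p)_\eta>p^{1/4}$ contributes at least $\frac18\log X$ to this sum.
\end{proof}

\section{The condition of the support problem}

In this section we assume (ND) and use the notation of \eqref{decomposition}.
The Galois extension $E/K$ is taken large enough to contain $\Lambda$
and the coefficients of the finitely many elements of $\calR(\Lambda)$ which occur.
Congruences between algebraic numbers are modulo a prime $\frakP$ of $E$ over $p$.
By Proposition~\ref{kummer}, for every $\sigma$ there is a set of $p$ of positive lower density
with a $\sigma$-prime satisfying:
\begin{itemize}
\item[(P0)] for $i\neq j$, the reduction of $\lambda_i/\lambda_j$ does not belong to that of $\Lambda_0$.
\end{itemize}

\begin{lemma}\label{vandermonde}
If \textup{(P0)} holds, then
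$$\dens\{n\mid u_n\equiv0,\ v_n\not\equiv0\}\geq\frac1J\dens\{n\mid F(n)\equiv0,\ G_1(n)\not\equiv0\}.$$
\end{lemma}

\begin{proof}
Let $N$ be the order of $(\Lambda_0\bmod\frakP)$.
Modulo $\frakP$, the sequences $F$ and $G_i$ have period $pN$ and
$$v_{n+pNj}\equiv\sum_{i=1}^J\lambda_i^nG_i(n)\,(\lambda_i^{pN})^j.$$
The multiplicative group of the residue field is cyclic of order coprime to $p$,
so by (P0) the $\lambda_i^{pN}$ are distinct modulo $\frakP$.
If $G_1(n)\not\equiv0$, a Vandermonde determinant shows that the sum
cannot vanish for $J$ consecutive values of $j$.
\end{proof}

\subsection{The choice of the primes}

Now let $d\geq400=m+3$. Define
\begin{align*}
\Lambda_1&=\langle x_1\cdots x_m,\ x_{m+1}x_{m+2},\ x_{m+3},\dots,x_{d-1}\rangle,\\
\Lambda'&=\langle x_1,\dots,x_{m-1}\rangle\times\Lambda_1.
\end{align*}
The group $\Lambda'$ has rank $d-2$.
By Lemma~\ref{elimination} there are $H_1,H_2\in\calR(\Lambda_0)$ such that
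$R=H_1F+H_2G_1$ is a non-zero element of $\calR(\Lambda')$. We expand
\begin{equation}\label{expansion}
R=\sum_{\vecb\in\Z^{m-1}}[x_1^{b_1}\cdots x_{m-1}^{b_{m-1}}]\,R_\vecb
\qquad\text{with }R_\vecb\in\calR(\Lambda_1),
\end{equation}
and we call $R_*$ one of the non-zero coefficients $R_\vecb$.

Choose $\sigma\in\Gal(E/K)$ acting on $\alpha_1,\dots,\alpha_d$ as
$$(1\ \ 2\ \cdots\ m)\,(m+1\ \ m+2).$$
It fixes $\alpha_d$ and every element of $\Lambda_1$.
Put $\xi=\alpha_3/\alpha_1$ and $\omega=\alpha_{m+2}/\alpha_{m+1}$.
Since $m$ is odd, modulo a $\sigma$-prime we have
\begin{equation}\label{frobenius}
\alpha_1^{p^2-1}\equiv\xi,\qquad\xi^{\Phi(p)}\equiv1,\qquad
\alpha_{m+1}^{p^m-1}\equiv\omega,\qquad\alpha_{m+2}^{p^m-1}\equiv\omega^{-1}\equiv\omega^p.
\end{equation}
Consider the following properties of a $\sigma$-prime:
\begin{itemize}
\item[(P1)] $\ord(\xi\bmod\frakP)\geq(\sqrt p/\log p)^{m-1}$;
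\item[(P2)] $\ord(\omega\bmod\frakP)\geq\sqrt p\,(\log p)^3$;
\item[(P3)] the given basis of $\Lambda_1$ satisfies no non-trivial multiplicative relation modulo $\frakP$
with exponents of absolute value at most $(\log p)^2$;
\item[(P4)] $\Phi(p)_\eta\leq p^{1/4}$.
\end{itemize}
By Proposition~\ref{large-order}, (P1) fails for $O(X/\log^2X)$ primes $p\leq X$.
By Lemma~\ref{erdos-murty}, (P2) fails for a set of density $0$.
A prime $p\leq X$ for which (P3) fails divides the norm of one of $(\log X)^{O(1)}$ non-zero numbers
of logarithmic height $O(\log^2X)$, so there are $(\log X)^{O(1)}$ of them.
By Lemma~\ref{smooth} we can therefore fix $\eta>0$ such that (P0)--(P4) hold together
for a set of $p$ of positive lower density.

Choose one such $\frakP$ for each of these $p$, and discard $p$ if $\frakP$ lies over a prime in $S$.
Call $\calP$ the remaining set. Since $S$ has Dirichlet density $0$, we have $\sum_{p\in\calP}1/p=\infty$.
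We will freely remove finitely many primes from $\calP$. For $p\in\calP$, define the periodic sets
$$U_p=\{n\mid u_n\equiv0\}\qquad\text{and}\qquad W_p=\{n\in U_p\mid v_n\not\equiv0\}.$$
Condition \SPn{} fails for every $n\geq0$ in $W_p$.
Implied constants below may depend on all the data which we have fixed, but not on $p$.

\subsection{The zeros of the first recurrence}

\begin{lemma}\label{zeros}
Let $p\in\calP$ and let $Q\geq1$ be an integer with $\gcd(Q,\Phi(p))\leq p^{5/4}$.
In every class modulo $Q$ the set $U_p$ has relative density $(1+O(p^{-1/25}))/p$,
uniformly in $Q$ and in the class.
\end{lemma}

\begin{proof}
Split the class into progressions $n=n_0+Q(p^2-1)j$.
Recall that $\sigma$ permutes the $a_i$ in the same way as the $\alpha_i$. So \eqref{frobenius} gives
$$u_n\equiv\Tr_{\F_{p^m}/\F_p}\bigl(a_1\alpha_1^{n_0}\,\xi^{Qj}\bigr)+\sum_{i>m}a_i\alpha_i^{n_0},$$
and the last sum reduces to an element of $\F_p$.
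The order of $(\xi^Q\bmod\frakP)$ divides $\Phi(p)$.
By (P1) it is at least $p^{m/2-7/4}(\log p)^{1-m}$, which exceeds $p^{m/2-9/5}$ for large $p$.
Now apply Lemma~\ref{trace}.
\end{proof}

\begin{lemma}\label{pairs}
Let $p'\in\calP$. For all primes $p>p'$ in $\calP$, with a number of exceptions bounded independently of $p'$, we have
$$\dens(U_p\cap U_{p'})=\frac{1+O(p^{-1/25})}{p}\dens(U_{p'}).$$
\end{lemma}

\begin{proof}
The set $U_{p'}$ has period $Q=(p'^{\,m}-1)(p'+1)$.
By Lemma~\ref{zeros}, it suffices to count the $p$ with $\gcd(Q,\Phi(p))>p^{5/4}$.
By (P4), this greatest common divisor has a divisor $e>p$ all of whose prime factors exceed $p'^{\,\eta}$.
The integer $Q$ has at most $k=(m+2)/\eta$ such prime factors, counted with multiplicity.
So there are at most $2^k$ choices for $e$.
For each of them, $p$ is smaller than $e$ and is one of at most $m^k$ roots of $\Phi$ modulo $e$.
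\end{proof}

\subsection{The common zeros}

\begin{lemma}\label{common}
For $p\in\calP$ we have $\dens\{n\in U_p\mid G_1(n)\equiv0\}=O\bigl(1/(p\log p)\bigr)$.
\end{lemma}

\begin{proof}
Every such $n$ satisfies $R(n)\equiv0$. So it belongs to one of the sets
$$Y_1=\{n\mid R_*(n)\equiv0\}\qquad\text{and}\qquad Y_2=\{n\mid R(n)\equiv0,\ R_*(n)\not\equiv0\}.$$

We first consider $Y_1$, which has period $p(p-1)$.
The leading coefficient of $R_*$ with respect to $t$ is a non-zero Laurent polynomial in the basis of $\Lambda_1$.
By (P3) and Lemma~\ref{covering}, it vanishes on a proportion $O(1/\log p)$ of the classes modulo $p-1$.
In each of the other classes, $R_*(n)\equiv0$ holds for $O(1)$ values of $n$ modulo $p$.
So $\dens(Y_1)=O(1/\log p)$.
Lemma~\ref{zeros} with $Q=p(p-1)$ gives $\dens(U_p\cap Y_1)=O(1/(p\log p))$.

Next we bound the density of $Y_2$.
Along a progression $n=n_0+p(p^2-1)j$, all the $R_\vecb(n)$ are constant modulo $\frakP$.
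By \eqref{frobenius} we have $x_i^n\equiv x_i^{n_0}\theta_i^j$ for $1\leq i<m$, where $\theta_i=\xi^{p^i}$.
If $R_*(n_0)\not\equiv0$, then \eqref{expansion} expresses $R(n)$
as a non-zero Laurent polynomial in $\theta_1^j,\dots,\theta_{m-1}^j$ with bounded exponents.

Suppose that $\prod\theta_i^{b_i}\equiv1$ with $\vecb\neq0$ and let $B(X)=\sum_{i=1}^{m-1}b_iX^i$.
The order of $(\xi\bmod\frakP)$ divides $B(p)$ and $\Phi(p)$, so it divides the resultant of $B$ and $\Phi$.
This resultant is non-zero, because $\Phi$ is irreducible and $B(X)/X$ has smaller degree.
Its absolute value is at most $(m|\vecb|)^{m-1}$.
By (P1) we get $|\vecb|\geq\sqrt p/(m\log p)$. Lemma~\ref{covering} now shows that
$$\dens(Y_2)=O\bigl((\log p)^2/\sqrt p\bigr).$$

Finally we use the transposition.
Every element of $\Lambda'$ is fixed by $\sigma^m$,
so $Y_2$ is a union of progressions $n=n_0+p(p^m-1)j$.
By \eqref{frobenius}, along such a progression we have
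$$u_n\equiv c_0+c_1\omega^{-j}+c_2\omega^{j}\qquad\text{with }c_1c_2\not\equiv0.$$
This vanishes for at most two values of $(\omega^j\bmod\frakP)$. By (P2) we conclude that
\[
\dens(U_p\cap Y_2)\leq\frac{2\dens(Y_2)}{\sqrt p\,(\log p)^3}=O\Bigl(\frac1{p\log p}\Bigr).\qedhere
\]
\end{proof}

\begin{prop}\label{saving}
Assume \textup{(ND)} with $d\geq400$ and let $J_0$ be the number of roots of $v$.
The integers $n\geq0$ satisfying \SPn{} lie in a periodic set of density at most $1-1/(8J_0^2)$.
\end{prop}

\begin{proof}
By Lemmas~\ref{vandermonde}, \ref{zeros} and~\ref{common},
we may suppose that $\dens(W_p)\geq1/(2J_0p)$ for all $p\in\calP$.
We may also suppose that the factors $1+O(p^{-1/25})$ in Lemmas~\ref{zeros} and~\ref{pairs} are at most $6/5$.

Take a finite subset of $\calP$ and let $s$ be the sum of $1/p$ over this subset.
Let $f(n)$ be the number of its elements $p$ with $n\in W_p$.
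The function $f$ is periodic with mean at least $s/(2J_0)$.
Since $W_p\subseteq U_p$, Lemmas~\ref{zeros} and~\ref{pairs} bound the mean of $f^2$ by
$$\sum_p\dens(U_p)+2\sum_{p'<p}\dens(U_p\cap U_{p'})\leq\frac{36}{25}s^2+O(s).$$
As $\sum_{p\in\calP}1/p$ diverges, we can choose the subset such that this is at most $2s^2$.
By the Cauchy--Schwarz inequality, $f$ is positive on a set of density at least $1/(8J_0^2)$.
On this set \SPn{} fails.
\end{proof}

\section{Positive results for the support problem}

\subsection{Recurrences of large order}

\begin{proof}[Proof of Theorem~\ref{main}]
Replace $u$ and $v$ by their restrictions to $M\Z+r$.
Their roots then generate a torsion-free group.
If the first alternative does not hold, (ND) is satisfied.
By Proposition~\ref{saving}, the $n$ satisfying \SPn{} lie in finitely many disjoint progressions
of total density at most $1-1/(8J_0^2)$.
On each of these progressions (ND) still holds with the same $J_0$, so we can apply the proposition again.
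After $k$ steps the total density is at most $(1-1/(8J_0^2))^k$.
Letting $k$ grow gives the second alternative.

If \SPn{} holds for all $n\geq0$, the first alternative holds for every $r$.
Interlacing the $M$ quotients gives a linear recurrence $w$ with $v=uw$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{unicity}]
Let $M$ be as in Theorem~\ref{main}.
The given set has positive upper density in some class $r$ modulo $M$.
By Theorem~\ref{main} and its proof, the restrictions of $u$ and $v$ to this class
divide each other in a ring $\calR(\Lambda)$. So they differ by a unit:
$$v_{Mn+r}=c_0\lambda_0^n\,u_{Mn+r}\qquad\text{with }c_0,\lambda_0\in K^*.$$
Write $v_n=\sum b_i\beta_i^n$. The two orders are equal and, after renumbering,
$\beta_i^M=\lambda_0\alpha_i^M$ and $b_i\beta_i^r=c_0a_i\alpha_i^r$.

The $\beta_i^M$ are distinct, so an automorphism sending $\alpha_i$ to $\alpha_j$ sends $\beta_i$ to $\beta_j$.
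By double transitivity, the quotients $\beta_i/\alpha_i$ are all equal or all distinct.
In the second case they generate an extension of $K$ with group $S_d$.
This is impossible, since they are $M$-th roots of $\lambda_0$ and $S_d$ is not solvable.
So they all equal some $\lambda\in K^*$, and $v_n=c_0\lambda^{n-r}u_n$ for every $n$.
\end{proof}

For sequences of integers we obtain a statement of the form which Erd\H{o}s asked for.

\begin{cor}
Let $u$ and $v$ be generic recurrences over $\Q$ of order at least $400$ whose terms of index $n\geq0$ are integers.
Assume that, for each of the two sequences, no prime divides all terms of large index.
If $u_n$ and $v_n$ have the same prime factors for a set of $n$ of positive upper density,
then $|u_n|=|v_n|$ for all $n$.
\end{cor}

\begin{proof}
By Theorem~\ref{unicity} we have $v_n=c\lambda^nu_n$.
A prime in the numerator or denominator of $\lambda$ would divide all terms of large index of $v$ or of $u$.
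So $\lambda=\pm1$, and then $c=\pm1$ for the same reason.
\end{proof}

\subsection{Recurrences of small order}

For small orders we combine Lemmas~\ref{elimination} and~\ref{vandermonde} with the method of J\"arviniemi.
We need two known results.
\begin{enumerate}
\item[(a)] Assume GRH for Dedekind zeta functions and let $z\in\bar\Q^*$ not be a root of unity.
Consider the primes of $\Q(z)$ of degree one modulo which $z$ generates a subgroup of index greater than $C$.
Their upper density tends to $0$ as $C\to\infty$ (\cite[Lemma 3.2]{Jarviniemi}, based on \cite{Lenstra}).
\item[(b)] Let $L$ be a number field, let $x_1,\dots,x_s\in L^*$ be multiplicatively independent
and let $P\in L[X_1,\dots,X_s]$.
Suppose that $Y^h-P(X_1^N,\dots,X_s^N)$ is absolutely irreducible for all $N\geq1$.
Then there is a progression such that $Y^h-P(x_1^k,\dots,x_s^k)$ is irreducible over $L$
for all $k$ in it with $P(x_1^k,\dots,x_s^k)\neq0$ (a special case of \cite[Theorem 1]{Zannier}).
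\end{enumerate}

\begin{theorem}\label{grh}
Assume GRH. Let $u$ be a generic recurrence of order $d\geq3$ over $K$ and let $v$ be any linear recurrence over $K$.
If \SPn{} holds for all $n\geq0$, then $u$ divides $v$.
\end{theorem}

\begin{proof}
As in the proof of Theorem~\ref{main}, it suffices to assume (ND) and to find one $n\geq0$ for which \SPn{} fails.
Let $R$ be given by Lemma~\ref{elimination} for $\Lambda'=\langle x_2/x_1,\dots,x_{d-1}/x_1\rangle$.
Choose $\sigma$ acting on the $\alpha_i$ as the cycle $(1\ 2\ \cdots\ d-1)$ and let $E_0$ be its fixed field in $E$.
Put
$$z=x_1\cdots x_{d-1}\qquad\text{and}\qquad c(k)=-a_d^{-1}(a_1x_1^k+\dots+a_{d-1}x_{d-1}^k).$$
These numbers lie in $E_0$, and $F(k)=a_d(1-c(k))$.
By Proposition~\ref{kummer} and (a), there are an integer $h\geq1$ and a set of $p$ of positive lower density
with a $\sigma$-prime which satisfies (P0) and modulo which the index of $\langle z\rangle$ in $\F_p^*$ divides $h$.

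The polynomial $\sum_{i<d}a_iX_i^N$ is squarefree for every $N$, so (b) applies to $Y^h-c(k)$.
By \eqref{restriction}, every progression contains some $k$ with $c(k)R(k)\neq0$.
So for any $s$ we can successively choose $k_1,\dots,k_s$ with $c(k_i)R(k_i)\neq0$ such that
$$L=E_0\bigl(\mu_h,\,c(k_1)^{1/h},\dots,c(k_s)^{1/h}\bigr)$$
has degree $h^s$ over $E_0(\mu_h)$.
In every coset of $\Gal(L/E_0(\mu_h))$ in $\Gal(L/E_0)$,
the proportion of elements which move all the chosen radicals is $(1-1/h)^s$.
By the Chebotarev Density Theorem, this bounds the density of the primes of $E_0$
modulo which no $c(k_i)$ is an $h$-th power.

Taking $s$ large, we find infinitely many of our $\sigma$-primes, not lying over $S$,
such that $c(k)$ reduces to an $h$-th power in $\F_p^*$ for some $k\in\{k_1,\dots,k_s\}$.
Then $z^jc(k)\equiv1$ for some $j$. Let
$$n=k+jp\,\frac{p^{d-1}-1}{p-1}.$$
We have $x_i^n\equiv z^jx_i^k$ for all $i<d$, and $p$ divides $n-k$.
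Hence $F(n)\equiv0$, and $R(n)\equiv R(k)\not\equiv0$ if $p$ is large.
It follows that $G_1(n)\not\equiv0$.
By Lemma~\ref{vandermonde}, Condition \SPn{} fails on a progression.
\end{proof}

\section{Appendix}

It remains to prove the bound for the orders of the reductions of $\xi$.
We adapt Laurent's proof of the six exponentials theorem by interpolation determinants (\cite{Laurent}),
replacing the analytic estimate by divisibility at many primes.

We use Philippon's zero estimate in the following form (\cite[Theorem 5.1]{Waldschmidt}).
Let $\Sigma\subseteq\Gm^r(\mathbb C)$ be a finite set containing the identity.
Suppose that a non-zero polynomial of degree at most $D$ in each variable
vanishes at all products of $r$ elements of $\Sigma$.
Then there is a proper connected algebraic subgroup $H$ of $\Gm^r$
such that $\Sigma$ meets at most $r!\,(2D)^r$ cosets of $H$.

\begin{proof}[Proof of Proposition~\ref{large-order}]
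Let $r=m-1$, let $\zeta$ be a primitive $m$-th root of unity and let $\calO=\Z[\zeta]$.
Since $\Phi(\sigma)$ kills $\xi$, the group generated by the $\sigma^i(\xi)$ is an $\calO$-module
on which $\zeta$ acts as $\sigma$. We write the action exponentially.
For $\beta\neq0$ we have $\xi^\beta\neq1$,
because $\beta$ divides a positive integer and $\xi$ is not a root of unity.

Consider the homomorphism
$$\gamma\colon\calO\to\Gm^r(E);\qquad\beta\mapsto(\xi^\beta,\xi^{\zeta\beta},\dots,\xi^{\zeta^{r-1}\beta}).$$
The monomial with exponents $(b_0,\dots,b_{r-1})$ takes the value $\xi^{\beta\beta'}$ at $\gamma(\beta)$,
where $\beta'=\sum b_i\zeta^i$.
So for $\beta\neq0$ the point $\gamma(\beta)$ lies in no proper algebraic subgroup.

Write $\calO(D)$ for the set of $\sum_{i<r}b_i\zeta^i$ with $0\leq b_i<D$, and take $D=\lceil(2L)^{1/r}\rceil$.
The set $\Sigma=\gamma(\calO(3rD))$ meets $(3rD)^r>r!\,(2D)^r$ cosets of every proper algebraic subgroup.
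By the zero estimate, the matrix
$$\bigl(\xi^{\beta\beta'}\bigr),\qquad\beta\in\calO(3r^2D),\quad\beta'\in\calO(D)$$
has linearly independent columns. Let $\Delta$ be a non-zero minor of size $D^r$.

The coordinates of $\beta\beta'$ are $O(D^2)$.
So there is a positive integer $A$, independent of $D$, such that
every $A^{D^2}\xi^{\beta\beta'}$ is an algebraic integer whose conjugates have absolute value at most $e^{O(D^2)}$.
Thus $\Delta'=A^{D^{r+2}}\Delta$ is a non-zero algebraic integer with
$$\log|N_{E/\Q}(\Delta')|=O(D^{r+2}).$$

Let $\frakP$ be a $\sigma$-prime over $p$ with $\ord(\xi\bmod\frakP)\leq L$.
Modulo $\frakP$, the element $\zeta$ acts as the $p$-th power.
So $\xi^\beta$ is congruent to a power of $\xi$, and its reduction determines that of the whole row of index $\beta$.
Hence the reduced matrix has at most $L\leq D^r/2$ distinct rows.
Subtracting congruent rows shows that $\Delta'$ has valuation at least $D^r/2$ at $\frakP$.
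Comparing with the norm, the number of such primes is $O(D^2)=O(L^{2/r})$.
\end{proof}

\end{document}
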